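\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathcal C}
\newcommand{\mcg}{\mathrm{MCG}}
\newcommand{\pmcg}{\mathrm{PMCG}}
\newcommand{\sd}{\mathbin{\triangle}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{The word problem for mapping class groups in time $O(n\log n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By work of Bestvina--Bromberg--Fujiwara, Petyt and Tao, a mapping class group has a quasi-median quasi-isometric embedding into a finite product of quasi-trees. We give an algorithm in which the tapes of a Turing machine play a role similar to that of the factors. Given a word of length $n$, the algorithm finds a uniform quasi-geodesic with the same endpoints in time $O(n\log n)$.

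As an application, the word problem for the mapping class group of any orientable surface of finite type, and in particular for any braid group, is solvable in time $O(n\log n)$. This is the bound suggested by Farb, and it improves the bound $O(n\log^3n)$ of Bell--Schleimer. For closed surfaces, we also determine the Nielsen--Thurston type in the same time.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{word problem} for a finitely generated group asks whether a given word of length $n$ represents the identity. Throughout this paper, the group and its generating set are fixed, and time is counted in steps of a deterministic multitape Turing machine. Known upper bounds for mapping class groups include
\begin{itemize}
\item $O(n^2)$ for braid groups, due to Thurston \cite[Chapter 9]{ECH92};
\item $O(n^2)$ for all mapping class groups, by Mosher's automatic structure \cite{Mos95} or by the action on measured train tracks \cite{HT00};
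\item $O(n\log^3n)$, due to Bell--Schleimer \cite{BS25}.
\end{itemize}
The last is the best bound known to us. It answers a question of Farb \cite[\S3]{Far06}, who asked for a subquadratic algorithm. Farb also suggested a specific bound, by analogy with relatively hyperbolic groups.

\begin{que}\label{que}
Is the word problem for mapping class groups solvable in time $O(n\log n)$?
\end{que}

We answer this question positively. The next two theorems are proved in Section~\ref{sec_apps}.

\begin{thm}\label{thm_wp}
The following groups have word problem solvable in time $O(n\log n)$.
\begin{itemize}
\item Mapping class groups of orientable surfaces of finite type, with or without punctures and boundary;
\item braid groups;
\item finitely generated subgroups of these groups.
\end{itemize}
\end{thm}

The Nielsen--Thurston type of a mapping class can be found in polynomial time \cite{BW16}, and in quadratic time for braids \cite{Cal14}. See \cite{MSTY24} for related quadratic algorithms.

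\begin{thm}\label{thm_nt}
Let $S$ be a closed orientable surface of genus at least two. One can decide in time $O(n\log n)$ whether a word of length $n$ in $\mcg(S)$ is periodic, reducible of infinite order, or pseudo-Anosov.
\end{thm}

One of our tools is \emph{property QT}: the group $G=\mcg(S)$ acts on an $\ell^1$-product of finitely many quasi-trees with undistorted orbits \cite{BBF21}, and the orbit map coarsely preserves medians \cite{Pet21}. Tao \cite{Tao24} proves both facts for a large class of relatively hierarchically hyperbolic groups. Following \cite{BBF21}, he measures a hierarchy path by pieces of finitely many shapes, and he sorts the pieces into finitely many families, each of which is arranged like a tree.

The embedding gives an invariant metric on $G$ that is additive along hierarchy paths, up to a bounded error. Our algorithm involves a similar sorting, in a form that a machine can handle. Our pieces are flips of triangulations, and each family is written on its own tape.

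To state the main theorem, let $d$ be the left-invariant pseudo-metric on $G$ pulled back from the product of quasi-trees (see Theorem~\ref{QT}).

\begin{defn}\label{good}
Let $C\ge0$.
\begin{enumerate}
\item The \emph{interval} $[a,b]_C$ is the set of $y\in G$ with $d(a,y)+d(y,b)\le d(a,b)+C$.
\item A sequence $y_0,\dots,y_m$ is \emph{$C$-monotone} if $y_j\in[y_i,y_l]_C$ whenever $i\le j\le l$.
\item A $C$-monotone sequence is a \emph{$C$-good path} if $d(y_{j-1},y_j)\le C$ for all $j$, and $m\le Cd(y_0,y_m)+C$.
\end{enumerate}
\end{defn}

A $C$-good path is recorded by its increments $y_{j-1}^{-1}y_j$. These form a word in the finite alphabet $\Sigma_C=\{s\in G\mid d(1,s)\le C\}$.

\begin{thm}\label{maintheorem}
Let $S$ be a closed orientable surface of genus at least two. There are a constant $C_0$ and a Turing machine that, given a word of length $n$ representing $x\in\mcg(S)$, writes down a $C_0$-good path from $1$ to $x$ in time $O(n\log n)$.
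\end{thm}

\begin{proof}[Sketch of proof]
By divide and conquer, it is enough to merge good paths from $a$ to $x$ and from $x$ to $b$ in linear time. The difficulty is that the parts that cancel may be far apart in the word, separated by long stretches that commute with them.

We work with sequences of flips of veering triangulations. Each flip involves two of the $k$ triangles, and we write it on the two corresponding tapes. Positions of the $k$ heads describe all the triangulations that can be reached by reordering the flips. In Section~\ref{sec_flip}, we show that the distance between two such triangulations is comparable to the displacement of the heads.

In Section~\ref{sec_approx}, we show that these triangulations are coarsely dense in the whole interval between the two ends of the sequence. It follows that every good path is shadowed by a sequence of flips.

In Section~\ref{sec_machine}, we find such a sequence with a finite automaton. We do this for both paths, starting at $x$, and then move the two sets of heads together for as long as possible. They stop near the median of $x,a,b$. The flips that remain give a good path from $a$ to $b$, whose constant does not depend on those of the input.
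\end{proof}

Several ingredients come from earlier work. Veering triangulations are due to Agol \cite{Ago11}, and their description by flat metrics to Gu\'eritaud \cite{Gue16}. The cubical structure formed by commuting splits of train tracks was studied by Hamenst\"adt \cite{Ham05}, whose results are close in spirit to those of Sections~\ref{sec_flip} and~\ref{sec_approx}; we give proofs of the statements that we need. Mosher \cite{Mos95} used finite automata to follow flips, and storing commuting letters on separate stacks is standard for right-angled Artin groups \cite{CGW09}. Bell and Schleimer also use divide and conquer, together with fast integer arithmetic. Our machine does no arithmetic with large integers, which is why only one logarithm appears.

The machine contains finite tables that depend on $S$, and we do not estimate their size. We do not know whether a Turing machine can solve the word problem in linear time.

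\section{Background}\label{sec_background}

Until Section~\ref{sec_apps}, $S$ is a closed oriented surface of genus $g\ge2$ and $G=\mcg(S)$. A constant is \emph{uniform} if it depends only on $S$ and on choices made once and for all.

\subsection{Subsurface projections and property QT}

A \emph{domain} is an isotopy class of connected essential subsurfaces other than pairs of pants. Annuli and $S$ itself are allowed. An annulus around a boundary curve of a non-annular domain $Y$ is not regarded as nested in $Y$. Each domain $Z$ has a curve graph $\C Z$. We fix a marking of $S$ and let $\pi_Z(x)\subset \C Z$ be the projection of its image under $x\in G$. Distances and Gromov products of projections are written $d_Z(a,b)$ and $(a|b)^Z_y$. The following facts hold for a uniform $E$.

\begin{itemize}
\item Each $\C Z$ is $E$-hyperbolic \cite{MM99}.
\item (BGI) If $Z$ is properly nested in $Y$ and $d_Z(a,b)>E$, then every geodesic from $\pi_Y(a)$ to $\pi_Y(b)$ passes within $E$ of $\pi_Y(\partial Z)$ \cite{MM00}.
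\item (Behrstock inequality) If $Y$ and $Z$ overlap, then $d_Y(x,\partial Z)\le E$ or $d_Z(x,\partial Y)\le E$ \cite{Beh06}.
\item A bound on $\sup_Zd_Z(a,b)$ gives a bound on the word distance between $a$ and $b$, and conversely \cite{MM00}.
\item Any $a,b,c\in G$ have a \emph{median} $\mu(a,b,c)\in G$. Its projection to each $\C Z$ is $E$-close to a center of the triangle spanned by the projections of $a,b,c$ \cite{BM11}.
\end{itemize}

\begin{thm}[{\cite{BBF21,Pet21}; see \cite[Theorem 1.2]{Tao24}}]\label{QT}
The group $G$ acts isometrically on a finite $\ell^1$-product of quasi-trees so that an orbit map is a quasi-isometric embedding. This map sends $\mu(a,b,c)$ uniformly close to the coordinatewise center of the images of $a,b,c$.
\end{thm}

We let $d$ be the pull-back of the $\ell^1$-metric by this orbit map. Its balls are finite.

\begin{lem}\label{between}
For $a,b,y\in G$, a bound on one of the quantities
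\[d(a,y)+d(y,b)-d(a,b),\qquad d(y,\mu(a,y,b)),\qquad \sup_Z\,(a|b)^Z_y\]
gives a bound on the other two.
\end{lem}

\begin{proof}
In a hyperbolic space, $(a|b)_y$ is the distance from $y$ to a center of $a,y,b$, up to a uniform error. Applying this in the quasi-trees and using Theorem~\ref{QT} compares the first two quantities. Applying it in the curve graphs compares the last two.
\end{proof}

We use the following rules, often without comment.

\begin{lem}\label{rules}
For every $C$ there is $C'$ such that the following hold.
\begin{enumerate}
\item If $y\in[a,b]_C$ and $a',b',y'$ are $C$-close to $a,b,y$, then $y'\in[a',b']_{C'}$.
\item If $\sum_jd(y_{j-1},y_j)\le d(y_0,y_m)+C$, then $y_0,\dots,y_m$ is $C$-monotone. In particular, if $y\in[a,b]_C$ and $y'\in[a,y]_C$, then $a,y',y,b$ is $2C$-monotone.
\item The point $\mu(a,b,c)$ lies in $[a,b]_{C'}\cap[b,c]_{C'}\cap[c,a]_{C'}$. Every point of $[a,b]_C\cap[b,c]_C\cap[c,a]_C$ is $C'$-close to it.
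\item $[x,a]_C\cap[x,b]_C\subset[x,\mu(x,a,b)]_{C'}$.
\end{enumerate}
\end{lem}

\begin{proof}
The first two items follow from the triangle inequality. The analogues of the last two hold in every $\C Z$, so Lemma~\ref{between} applies.
\end{proof}

\subsection{Laminations and train tracks}

We refer to \cite{PH92} for train tracks. A track is \emph{complete} if it is recurrent and transversely recurrent and all its complementary regions are trigons. A track carried by a transversely recurrent track is transversely recurrent. The vertex cycles of a complete track fill $S$. Bi-infinite train paths lift to quasi-geodesics and are determined by their endpoints at infinity, so a carried lamination is carried in only one way.

A \emph{direction} is a point $\xi$ of the Gromov boundary $\partial\C Y$ of some domain $Y$. We write $y_n\to\xi$ if $\pi_Y(y_n)$ converges to $\xi$. A direction determines a minimal geodesic lamination $\nu(\xi)$. This is the core curve if $Y$ is an annulus, and otherwise it is the ending lamination in $Y$ given by Klarreich's theorem \cite{Kla99}.

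\begin{lem}\label{directions}
\leavevmode
\begin{enumerate}
\item If $d(1,y_n)\to\infty$, then a subsequence of $(y_n)$ converges to some direction.
\item Suppose that $y_n\to\xi$ and $y_n\in[a_n,b_n]_C$. Then a subsequence of $(a_n)$ or of $(b_n)$ converges to $\xi$. If $a_n$ is constant, then $b_n\to\xi$.
\item Suppose that curves $c_n$ are carried by a complete track $\tau$ and that $c_n\to\xi$. Then $\tau$ carries $\nu(\xi)$, and the weight of $c_n$ tends to infinity on each branch used by $\nu(\xi)$.
\end{enumerate}
\end{lem}

\begin{proof}
Item (1) follows from the compactness of the union of $G$ with its hierarchical boundary \cite[Theorem 3.4]{DHS17}. For (2), Lemma~\ref{between} and hyperbolicity show that one of $(y_n|a_n)^Y_1$ and $(y_n|b_n)^Y_1$ is at least $d_Y(1,y_n)$ minus a constant.

In (3), the lengths of the $c_n$ tend to infinity, and every Hausdorff limit of their geodesic representatives contains $\nu(\xi)$. For an annulus, this holds because $c_n$ spirals more and more around the core. For other domains, it follows from \cite{Kla99,Ham06}, applied to the arcs of $c_n\cap Y$. Hence the train path of $c_n$ contains longer and longer segments of a train path that represents a leaf of $\nu(\xi)$. We conclude by minimality.
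\end{proof}

\subsection{Veering triangulations}

Consider a triangulation $\sigma$ of $S$ with $4g-4$ vertices, in which loops and multiple edges are allowed. It has $k=12g-12$ triangles, which we label by $1,\dots,k$. Suppose that the edges are colored red and blue so that every triangle has sides of both colors.

In each triangle, two sides have the same color. Order them counterclockwise around their common corner. If they are red, we call the first \emph{wide} and the second \emph{tall}. If they are blue, we call the first tall and the second wide. In each triangle, join the midpoint of the wide side to the other two midpoints. This gives a smooth graph $\tau(\sigma)$ with one branch for each edge of $\sigma$. A train path passes through a triangle between the wide side and one of the other sides. Each triangle contains one cusp, which faces the corner opposite the wide side. Using tall sides instead gives $\tau^*(\sigma)$.

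\begin{defn}
We say that $\sigma$ is \emph{veering} if $\tau(\sigma)$ and $\tau^*(\sigma)$ are complete train tracks.
\end{defn}

Suppose that an edge $e$ is wide in both adjacent triangles. These triangles form a quadrilateral whose sides alternate in color. A \emph{flip} removes $e$ and inserts the other diagonal, with either color. The new edge is tall in both new triangles. If $\sigma'$ is the result, then $\tau(\sigma')$ is a split of $\tau(\sigma)$, and $\tau^*(\sigma)$ is a split of $\tau^*(\sigma')$. The two labels travel with the two cusps of $\tau(\sigma)$. The \emph{name} of the flip consists of these two labels and the colors of the old and new edges. Given its name, the flip can be performed or undone in at most one way.

A \emph{flip path} is a sequence of veering triangulations, each obtained from the previous one by a flip. Our statements about flip paths have mirror versions, in which paths are read backwards and $\tau$ is replaced by $\tau^*$.

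\begin{notation}
We consider veering triangulations up to isotopies of $S$, which may move the vertices. The group $G$ acts on them with finitely many orbits. The action is free, since a homeomorphism that preserves every triangle and its wide side is isotopic to the identity. Fix orbit representatives, and let $f(\sigma)\in G$ be the element such that $f(\sigma)^{-1}\sigma$ is one of them. Inside distances, projections, medians and intervals, we write $\sigma$ for $f(\sigma)$.
\end{notation}

Thus a ball contains only finitely many veering triangulations, and a flip moves $\sigma$ a uniformly bounded distance. The vertex cycles of $\tau(\sigma)$ and $\tau^*(\sigma)$ have uniformly bounded weights, and their nonempty projections are uniformly close to those of $\sigma$.

\section{Distance formula for flip paths}\label{sec_flip}

Let $A$ be a flip path from $\sigma^-$ to $\sigma^+$. We also write $A$ for its set of flips. Give $A$ the partial order generated by declaring $p<q$ whenever $p$ comes before $q$ and shares a label with it. An \emph{ideal} is a subset of $A$ that is closed under passing to smaller elements.

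\begin{lem}\label{ideals}
\leavevmode
\begin{enumerate}
\item Every listing of $A$ compatible with $<$ is a flip path from $\sigma^-$ to $\sigma^+$. The edges removed and created by a flip do not depend on the listing. Hence each ideal $I$ defines a veering triangulation $\sigma_I$, and if $I\subset J$, then $J-I$ gives a flip path from $\sigma_I$ to $\sigma_J$.
\item If an edge of $\sigma_I$ is wide on both sides and is removed by $p\in A-I$, then $I\cup\{p\}$ is an ideal.
\end{enumerate}
\end{lem}

\begin{proof}
Two compatible listings differ by exchanges of consecutive flips that share no label. Such flips $\sigma\to\sigma'\to\sigma''$ take place in quadrilaterals with disjoint interiors, so they can be performed in the other order $\sigma\to\rho\to\sigma''$. The track $\tau(\rho)$ is recurrent because it splits to $\tau(\sigma'')$. It is transversely recurrent because it is carried by $\tau(\sigma)$. The mirror argument applies to $\tau^*(\rho)$, so $\rho$ is veering. This proves (1).

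A triangle can only be destroyed by flipping its wide side. So in (2), $p$ is the first flip of $A-I$ that involves either of its two labels.
\end{proof}

The flips involving the label $i$ form a chain $A_i$, which we call the \emph{$i$th tape}. An ideal $I$ is determined by its \emph{head positions} $|I\cap A_i|$ for $i=1,\dots,k$. Intersecting ideals corresponds to taking the minimum in each coordinate.

\begin{prop}\label{monotone}
There is a uniform $C_1$ such that every finite flip path is a $C_1$-good path.
\end{prop}

\begin{proof}
Masur--Mosher--Schleimer \cite[Theorem 5.5]{MMS12} show that the vertex cycles of a splitting sequence of birecurrent tracks project to a uniform unparametrized quasi-geodesic in $\C Z$, for every domain $Z$ to which the last track projects. Complete tracks project to all domains. By the Morse Lemma and Lemma~\ref{between}, flip paths are $C$-monotone for a uniform $C$.

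No triangulation occurs twice in a flip path. Indeed, take a multicurve with positive weights on the later track. Its total weight on the earlier track is strictly larger, whereas a multicurve is carried by a given track in only one way.

A flip path whose ends are at distance at most $C+1$ stays in a ball of radius $2C+1$. It therefore has fewer than $L$ flips, for a uniform $L$. So in any flip path $\sigma_0,\sigma_1,\dots$ we have
\[d(\sigma_0,\sigma_{j+L})\ge d(\sigma_0,\sigma_j)+d(\sigma_j,\sigma_{j+L})-C\ge d(\sigma_0,\sigma_j)+1.\]
This gives the required bound on the length.
\end{proof}

If a lamination is carried by $\tau(\sigma)$, we say that it \emph{crosses} an edge when it uses the dual branch.

\begin{lem}\label{removed}
Fix $\sigma$, and let $A_n$ be flip paths from $\sigma$ to $\sigma_n$. If $\sigma_n\to\xi$, then $\tau(\sigma)$ carries $\nu(\xi)$. Moreover, for all large $n$, every edge of $\sigma$ crossed by $\nu(\xi)$ is removed by a flip of $A_n$.
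\end{lem}

\begin{proof}
Let $\xi\in\partial\C Y$, and choose a vertex cycle $c_n$ of $\tau(\sigma_n)$ that projects to $Y$. Then $c_n\to\xi$, and $\tau(\sigma)$ carries $c_n$. On an edge that is not removed by $A_n$, the curve $c_n$ has the same weight in $\tau(\sigma)$ as in $\tau(\sigma_n)$. That weight is uniformly bounded, so Lemma~\ref{directions}(3) gives both claims.
\end{proof}

The next theorem says that head positions give coordinates of the same kind as those in Theorem~\ref{QT}.

\begin{thm}[Distance formula for flip paths]\label{formula}
There is a uniform $C_2$ such that any two ideals $I,J$ of a flip path satisfy
\[\frac1{C_2}\,d(\sigma_I,\sigma_J)\le|I\sd J|\le C_2\,d(\sigma_I,\sigma_J)+C_2\]
and
\[d\big(\sigma_{I\cap J},\mu(\sigma^-,\sigma_I,\sigma_J)\big)\le C_2.\]
\end{thm}

\begin{proof}
We claim that $\sigma_{I\cap J}\in[\sigma_I,\sigma_J]_C$ for a uniform $C$. Suppose not, and take a sequence of counterexamples $I_n,J_n\subset A_n$. After translating and passing to a subsequence, $\sigma_{I_n\cap J_n}$ is a fixed triangulation $\sigma$. By Lemma~\ref{between}, the medians $\mu(\sigma_{I_n},\sigma,\sigma_{J_n})$ tend to infinity. By Lemma~\ref{directions}, we may assume that they converge to a direction $\xi$, and then $\sigma_{I_n}\to\xi$ and $\sigma_{J_n}\to\xi$.

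Let $e$ be an edge of $\sigma$ crossed by $\nu(\xi)$. For large $n$, Lemma~\ref{removed} shows that the flip of $A_n$ that removes $e$ lies both in $I_n-J_n$ and in $J_n-I_n$. This contradiction proves the claim.

The inequalities for $|I\sd J|$ follow by applying Proposition~\ref{monotone} to the flip paths from $\sigma_{I\cap J}$ to $\sigma_I$ and to $\sigma_J$. That proposition also gives $\sigma_{I\cap J}\in[\sigma^-,\sigma_I]_{C_1}\cap[\sigma^-,\sigma_J]_{C_1}$. The last inequality then follows from Lemma~\ref{rules}(3).
\end{proof}

\section{Approximation of intervals via flip paths}\label{sec_approx}

In this section, we show that the triangulations $\sigma_I$ are coarsely dense in the interval between $\sigma^-$ and $\sigma^+$. The main point is that one can advance in one domain while leaving the rest of the surface alone.

\begin{lem}\label{stabilize}
Let $\rho_0,\rho_1,\dots$ be an infinite flip path. Let $\eta$ be a minimal geodesic lamination that is carried by every $\tau(\rho_i)$ and crosses infinitely many of the removed edges. Then the following hold for all large $i$.
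\begin{enumerate}
\item Every edge of $\rho_i$ crossed by $\eta$ is removed later.
\item If a side of a triangle met by $\eta$ is not crossed by $\eta$, then it is never removed.
\item Every curve that can be isotoped off $\eta$ is homotopic to a closed path of edges of $\rho_i$ not crossed by $\eta$.
\item If $\eta$ is a closed curve, then the branches that it uses form an embedded circle.
\end{enumerate}
\end{lem}

\begin{proof}
We first describe the effect of a flip on a train path that is carried both before and after it. For each triangle along the path, write $+$ if the path leaves through the wide side, and $-$ if it enters through the wide side. A crossing of the flipped edge reads $+-$. After the flip, this becomes $-+$ if the path crosses the new edge, and a single sign otherwise.

Suppose that an edge $e$ is crossed by $\eta$ and is never removed. By minimality, $e$ cuts the leaves of $\eta$ into segments that follow finitely many finite train paths. Each later flip of a crossed edge changes the sign word of at least one of these paths. A finite word allows only finitely many changes of the above kind. This contradicts the hypothesis and proves (1).

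If the flipped edge is not crossed by $\eta$, then $\eta$ misses both adjacent triangles, so the new edge is not crossed either. Hence the number of crossed edges never increases. Take $i$ so large that this number has become constant. From then on, flipping a crossed edge creates a crossed edge.

Let $e$ be as in (2). It is not wide in the triangle met by $\eta$, so it cannot be flipped while that triangle exists. When the triangle is destroyed, $\eta$ crosses the new edge and thus meets both new triangles. So $e$ is again a side of a triangle met by $\eta$. This proves (2).

Now place $\eta$ in normal position with respect to $\rho_i$, and cut its complement along the edges. Each piece contains a vertex or is a rectangle between parallel arcs. If $\eta$ crosses all three sides of a triangle, then the piece at the corner opposite the wide side reaches the wide side. It continues as a strip of rectangles, which is either infinite or ends in another piece of the same kind. In the second case, we get an arc between vertices that is disjoint from $\eta$ and follows a train path. Call such an arc a \emph{connection}.

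The number of edge crossings of a connection does not increase under flips, and it drops when the first edge crossed is flipped. By (1), a connection would eventually become a newly created edge. This edge would replace a crossed edge without being crossed, contrary to the choice of $i$. So there are no connections.

It follows that each complementary region of $\eta$ is obtained by attaching infinite spikes to a neighborhood of a component of the subcomplex missed by $\eta$. This proves (3). If $\eta$ is closed, then all strips are finite, so no triangle has three crossed sides. This proves (4).
\end{proof}

\begin{lem}\label{confined}
Let $\xi\in\partial\C Y$ and $\nu=\nu(\xi)$. Let $\rho_0,\rho_1,\dots$ be an infinite flip path such that every $\tau(\rho_i)$ carries $\nu$ and every removed edge is crossed by $\nu$. Then there is $K$ such that $d_Z(\rho_0,\rho_i)\le K$ for all $i$ and all domains $Z$ not nested in $Y$.
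\end{lem}

\begin{proof}
We may assume that $Y\ne S$. Choose a finite family of curves consisting of the components of $\partial Y$ and of curves that fill each complementary component other than annuli and pairs of pants. By Lemma~\ref{stabilize}(3), each curve $c$ in this family is homotopic to a path of uncrossed edges in some $\rho_i$. Uncrossed edges are never removed, so the curves $f(\rho_i)^{-1}c$ range over a finite set. Therefore $d_Z(\rho_i,c)$ is bounded independently of $i$ and $Z$. This proves the lemma for all $Z$ to which some curve of the family projects.

It remains to consider the case where $Y$ is not an annulus and $Z$ is the annulus around a component $\alpha$ of $\partial Y$. Suppose that $d_Z(\rho_0,\rho_i)$ is unbounded. Then a subsequence of $(\rho_i)$ converges to a point of $\partial\C Z$. By Lemma~\ref{removed}, every $\tau(\rho_i)$ carries $\alpha$, and every edge crossed by $\alpha$ is removed later. In particular, these edges are crossed by $\nu$, and Lemma~\ref{stabilize} applies to $\alpha$ as well as to $\nu$.

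Fix a large $i$. By item (4) of that lemma, $\alpha$ runs along an embedded circle of $\tau(\rho_i)$. By item (2) for $\alpha$, the remaining sides of the triangles along this circle are never removed. By item (1) for $\nu$, they are not crossed by $\nu$. So a leaf of $\nu$ runs along the circle and never leaves it. Thus $\nu=\alpha$, a contradiction.
\end{proof}

\begin{prop}\label{dense}
For every $C$ there is $R$ such that the following holds. If $A$ is a flip path from $\sigma^-$ to $\sigma^+$ and $y\in[\sigma^-,\sigma^+]_C$, then $d(\sigma_I,y)\le R$ for some ideal $I$ of $A$.
\end{prop}

\begin{proof}
Suppose not. Then there are flip paths $A_n$ from $\sigma_n^-$ to $\sigma_n^+$ and points $y_n\in[\sigma_n^-,\sigma_n^+]_C$ with $\min_Id(\sigma_I,y_n)\to\infty$. After translating and passing to a subsequence, each minimum is attained at the same triangulation $\rho_0$. By Lemma~\ref{directions}, we may assume that $y_n\to\xi\in\partial\C Y$, and that $\sigma_n^+\to\xi$ or $\sigma_n^-\to\xi$. We treat the first case; the second is its mirror version. Put $\nu=\nu(\xi)$.

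We construct an infinite flip path $\rho_0,\rho_1,\dots$ and infinite sets of indices $N_0\supset N_1\supset\cdots$ such that $\rho_i$ comes from an ideal of $A_n$ for all $n\in N_i$. Suppose that $\rho_i$ is given. By Lemma~\ref{removed}, $\tau(\rho_i)$ carries $\nu$. Fix a positive measure on $\tau(\rho_i)$, and let $e$ have the largest weight among the edges crossed by $\nu$. Then $e$ is wide on both sides, since otherwise $\nu$ would cross a wide side of larger weight. For large $n\in N_i$, the edge $e$ is removed by a flip of $A_n$, again by Lemma~\ref{removed}. By Lemma~\ref{ideals}(2), this flip can be added to the ideal. It has the same name for infinitely many $n$, which defines $\rho_{i+1}$ and $N_{i+1}$.

We claim that there is $K'$, independent of $i$, such that $\rho_i\in[\rho_0,y_n]_{K'}$ for all large $n\in N_i$. By Lemma~\ref{between}, we have to bound $(\rho_0|y_n)^Z_{\rho_i}$ for every $Z$. By Proposition~\ref{monotone}, $(\rho_0|\sigma_n^+)^Z_{\rho_i}$ is uniformly bounded. There are three cases.
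\begin{itemize}
\item If $Z$ is not nested in $Y$, then $d_Z(\rho_0,\rho_i)\le K$ by Lemma~\ref{confined}.
\item If $Z=Y$, then $(\sigma_n^+|y_n)^Y_{\rho_i}\to\infty$, and hyperbolicity gives the bound.
\item If $Z$ is properly nested in $Y$, we may assume that $d_Z(\rho_0,\rho_i)>E$. By BGI, $\pi_Y(\partial Z)$ lies in a bounded set that depends only on $i$. For large $n$, a geodesic from $\pi_Y(y_n)$ to $\pi_Y(\sigma^+_n)$ stays far from this set. So $d_Z(y_n,\sigma_n^+)\le E$, which gives the bound.
\end{itemize}
This proves the claim.

By Proposition~\ref{monotone}, we can choose $i$ with $d(\rho_0,\rho_i)>K'$. For large $n\in N_i$, we get
\[d(\rho_i,y_n)\le d(\rho_0,y_n)-d(\rho_0,\rho_i)+K'<d(\rho_0,y_n).\]
This contradicts the choice of $\rho_0$.
\end{proof}

\begin{cor}\label{shadow}
For every $C$ there is $R$ such that the following holds. If $A$ is a flip path from $\sigma^-$ to $\sigma^+$ and the sequence $\sigma^-,y_0,\dots,y_m,\sigma^+$ is $C$-monotone, then there are ideals $I_0\subset\dots\subset I_m$ with $d(\sigma_{I_j},y_j)\le R$ for all $j$.
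\end{cor}

\begin{proof}
By Proposition~\ref{dense}, choose ideals $J_j$ with $\sigma_{J_j}$ boundedly close to $y_j$. Put $I_j=\bigcap_{l\ge j}J_l$. These ideals are nested. Since there are only $k$ head positions, $I_j$ is the intersection of $J_j$ with at most $k$ of the ideals $J_l$, $l\ge j$.

Suppose that $\sigma_I$ is $r$-close to $y_j$ and that $l\ge j$. Then $\sigma_I\in[\sigma^-,\sigma_{J_l}]_{r'}$, where $r'$ depends only on $r$ and $C$. By Lemma~\ref{between} and Theorem~\ref{formula}, the distance from $\sigma_{I\cap J_l}$ to $y_j$ is bounded in terms of $r$ and $C$. Applying this at most $k$ times proves the corollary.
\end{proof}

Finally, we show that there are enough flip paths.

\begin{prop}\label{exists}
There is a uniform $R_0$ such that for all $a,b\in G$, some flip path starts within $R_0$ of $a$ and ends within $R_0$ of $b$.
\end{prop}

\begin{proof}
Fix a pseudo-Anosov element $\varphi$ all of whose singularities have three prongs \cite{MS93}, and let $\lambda^\pm\in\partial\C S$ be its laminations. Recall that $d_Z(1,\varphi^j)$ is bounded over all $j\in\Z$ and all $Z\neq S$. By hyperbolicity, we can choose $\lambda'\in\{a\lambda^+,a\lambda^-\}$ with $(\lambda'|b)^S_a$ uniformly bounded. We can then choose $\lambda\in\{b\lambda^+,b\lambda^-\}$ with $(\lambda'|\lambda)^S_b$ uniformly bounded.

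The laminations $\lambda$ and $\lambda'$ are distinct, minimal and maximal. So they correspond to the vertical and horizontal foliations of a quadratic differential $q$ \cite{GM91}, which has simple zeros and no vertical or horizontal saddle connections. Let $\sigma_t$ be the $\ell^\infty$-Delaunay triangulation of $\mathrm{diag}(e^t,e^{-t})q$, whose triangles are inscribed in squares with no singularity inside. Color an edge red if its slope is positive, and blue otherwise. Then wide and tall have their geometric meanings. As $t$ increases, $\sigma_t$ changes by a discrete sequence of flips; see \cite[\S2]{Gue16} and \cite[\S2]{MT17}.

Each $\sigma_t$ is veering in our sense. Indeed, every vertex has three cusps, and the widths of the edges give a positive measure on $\tau(\sigma_t)$. When drawn by joining midpoints, this track is transverse to the horizontal foliation. Long horizontal segments therefore close up to curves that cross any given branch and form no bigon with the track. So $\tau(\sigma_t)$ is complete, and similarly so is $\tau^*(\sigma_t)$.

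Since $\lambda$ is minimal, the $q$-widths of the edges of $\sigma_t$ tend to zero as $t\to\infty$. Hence the intersection numbers of the vertex cycles with $\lambda$ tend to zero, and $\sigma_t\to\lambda$ by \cite{Kla99}. Similarly, $\sigma_{-t}\to\lambda'$.

For large $t$, we claim that $b\in[\sigma_{-t},\sigma_t]_C$ and $a\in[\sigma_{-t},b]_C$ for a uniform $C$. The Gromov products in $\C S$ are bounded by the choice of $\lambda$ and $\lambda'$. Let $Z\ne S$, and suppose that $d_Z(b,\sigma_{-t})$ and $d_Z(b,\sigma_t)$ both exceed $E$. By BGI, $\partial Z$ is uniformly close to $\pi_S(b)$. A geodesic from $\pi_S(\sigma_t)$ to a point $\pi_S(b\varphi^j)$ near $\lambda$ stays far from $\pi_S(b)$. So $d_Z(b,\sigma_t)\le d_Z(b,b\varphi^j)+E$, which is uniformly bounded. This gives the first inclusion, and the second is proved in the same way.

Thus $\sigma_{-t},a,b,\sigma_t$ is $2C$-monotone, and Corollary~\ref{shadow} finishes the proof.
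\end{proof}

\section{Construction of the machine}\label{sec_machine}

For $x,a\in G$, a \emph{flip path from $x$ to $a$} means a flip path whose ends $\sigma^-,\sigma^+$ are within $R_0$ of $x,a$ respectively. We record it by $x^{-1}\sigma^-$ and $a^{-1}\sigma^+$, which range over a finite set, and by the list of the names of its flips. Like the record of a good path, this is unchanged under left translation.

\subsection{From good paths to flip paths}

\begin{prop}\label{refine}
For every $C$, there is a Turing machine that converts a $C$-good path from $x$ to $a$ into a flip path from $x$ to $a$ in linear time.
\end{prop}

\begin{proof}
Let the input be $y_0,\dots,y_m$. Put $y_{-1}=y_0$, $y_{m+1}=y_m$ and $s_j=y_{j-1}^{-1}y_j\in\Sigma_C$. Let $\mathcal V_r$ be the finite set of veering triangulations within $r$ of the identity. Given $R\ge R_0$, a \emph{run} is a sequence $\rho_{-1},\dots,\rho_{m+1}$ in $\mathcal V_R$ such that
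\begin{itemize}
\item $\rho_{-1}$ and $\rho_{m+1}$ lie in $\mathcal V_{R_0}$;
\item for $0\le j\le m+1$, there is a flip path, possibly with no flips, from $\rho_{j-1}$ to $s_j\rho_j$.
\end{itemize}

Take a flip path from $x$ to $a$ given by Proposition~\ref{exists}. Its ends make $\sigma^-,y_0,\dots,y_m,\sigma^+$ monotone, with a constant that depends only on $C$. By Corollary~\ref{shadow}, a run exists for some $R=R(C)$. We fix this $R$.

The machine stores a finite table. For each $(\rho,s,\rho')\in\mathcal V_R\times\Sigma_C\times\mathcal V_R$, the table contains one flip path from $\rho$ to $s\rho'$, if there is any. In a first pass from left to right, the machine writes at position $j$ the set of values of $\rho_j$ that can be reached from $\mathcal V_{R_0}$. In a second pass from right to left, it selects a run. In a third pass, it concatenates the corresponding entries of the table.
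\end{proof}

\subsection{Cancellation of flip paths}

\begin{prop}\label{cancel}
There are a uniform $C_0$ and a Turing machine with the following property. Given flip paths $A$ from $x$ to $a$ and $B$ from $x$ to $b$, the machine writes down in linear time
\begin{enumerate}
\item a $C_0$-good path from $a$ to $b$;
\item a $C_0$-good path from $x$ to a point within $C_0$ of $\mu(x,a,b)$.
\end{enumerate}
\end{prop}

Write $\sigma_I$ for the triangulations coming from ideals of $A$, and $\rho_J$ for those coming from ideals of $B$. Given constants $D$ and $L$, we say that a pair $(I,J)$ is \emph{matched} if $d(\sigma_I,\rho_J)\le D$. A \emph{move} replaces a matched pair $(I,J)$ by a matched pair $(I',J')$ with
\[|I'|>|I|,\qquad|I\sd I'|\le L,\qquad|J\sd J'|\le L.\]
Note that a move may undo some flips.

\begin{lem}\label{stop}
There are uniform $D\ge2R_0$ and $L$ such that if a matched pair $(I,J)$ admits no move, then $\sigma_I$ and $\rho_J$ are uniformly close to $z=\mu(x,a,b)$.
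\end{lem}

\begin{proof}
By Proposition~\ref{dense}, there is an ideal $M$ of $A$ with $\sigma_M$ uniformly close to $z$. Let $I'\subset M$ be an ideal. By Proposition~\ref{monotone}, $\sigma_{I'}$ lies in a uniform interval between $x$ and $z$, and hence in a uniform interval between $x$ and $b$. Applying Proposition~\ref{dense} to $B$, we obtain a uniform $D\ge2R_0$ such that
\begin{equation}\label{partner}
\text{every ideal $I'\subset M$ belongs to a matched pair $(I',J')$.}
\end{equation}

Now let $(I,J)$ be any matched pair. Then $\sigma_I$ lies in uniform intervals between $x$ and $a$ and between $x$ and $b$. By Lemma~\ref{rules}(4), it lies in a uniform interval between $x$ and $\sigma_M$. By Theorem~\ref{formula}, $\sigma_{I\cap M}$ is uniformly close to $\sigma_I$, and so $|I-M|\le K$ for a uniform integer $K$.

Suppose that $|M-I|>K$. Adding flips one at a time, choose an ideal $I'$ with $I\cap M\subset I'\subset M$ and $|I'-I|=K+1$. Then $|I'|>|I|$ and $|I\sd I'|\le2K+1$. Choose $J'$ by \eqref{partner}. By Theorem~\ref{formula},
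\[d(\rho_J,\rho_{J'})\le2D+C_2(2K+1),\]
and thus $|J\sd J'|\le L$ for a uniform $L\ge2K+1$. So $(I,J)$ admits a move.

Therefore, if there is no move, then $|I\sd M|\le2K$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cancel}]
The machine copies the names in $A_1,\dots,A_k$ and $B_1,\dots,B_k$ onto $2k$ tapes. It represents a matched pair $(I,J)$ by the head positions. It keeps the $G$-orbit of $(\sigma_I,\rho_J)$ in its finite control, which is possible because $d(\sigma_I,\rho_J)\le D$.

A flip with labels $i,j$ can be added to $I$ exactly when the next symbols on tapes $i$ and $j$ both carry these two labels. The same test on the previous symbols tells whether a flip can be deleted from $I$. Any ideal $I'$ is reached from $I$ by deleting flips down to $I\cap I'$ and then adding flips. So the possible moves, and their effect on the orbit of $(\sigma_I,\rho_J)$, are determined by the finite control and the cells within distance $L$ of the heads. Thus a move is found and made in bounded time.

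The machine starts at the matched pair $(\emptyset,\emptyset)$ and moves for as long as it can. Each move increases $|I|$, so it stops after at most $|A|$ moves, at some pair $(I,J)$. By Lemma~\ref{stop}, $\sigma_I$ and $\rho_J$ are uniformly close to $z$. The sequence $x,\sigma^-,\dots,\sigma_I$ given by the flips of $I$ is then as required in (2).

For (1), consider the sequence
\[a,\ \sigma^+,\dots,\sigma_I,\ \rho_J,\dots,\rho^+,\ b,\]
which follows $A-I$ backwards and then $B-J$ forwards. Both halves are uniformly good by Proposition~\ref{monotone}. They meet near $z$, which lies in a uniform interval between $a$ and $b$. To see that the sequence is uniformly monotone, apply Lemma~\ref{rules}(2) to any three of its terms together with $a$, $\sigma_I$ and $b$. Its length is at most linear in $d(a,z)+d(z,b)$, and hence in $d(a,b)$. So it is $C_0$-good for a uniform $C_0$.

The machine lists $I$, $A-I$ and $B-J$ by moving the heads one flip at a time. The increment of a flip depends only on its name and on the orbit of the current triangulation. So both outputs are written in linear time.
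\end{proof}

\subsection{Proof of Theorem~\ref{maintheorem}}

\begin{proof}
Let $C_0$ be given by Proposition~\ref{cancel}. Enlarge it so that $1,s$ is a $C_0$-good path for every generator or inverse generator $s$. We use the machine of Proposition~\ref{refine} with $C=C_0$.

Suppose that we have $C_0$-good paths from $1$ to $u$ and from $1$ to $v$. Reversing the first and translating the second gives $C_0$-good paths from $u$ to $1$ and from $u$ to $uv$. Propositions~\ref{refine} and~\ref{cancel} turn these into a $C_0$-good path from $1$ to $uv$ in linear time. We call this operation a \emph{merge}.

Regard each letter of the input as a block. In each round, the machine scans the list of blocks and merges them in consecutive pairs, clearing its work tapes after every merge. A block that comes from $\ell$ input letters is a $C_0$-good path with ends at distance $O(\ell)$, so it has length $O(\ell)$. Hence each round takes time $O(n)$, with a constant that does not depend on the round. After $\lceil\log_2n\rceil$ rounds, one block remains.
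\end{proof}

\section{Applications}\label{sec_apps}

\subsection{The word problem}

\begin{proof}[Proof of Theorem~\ref{thm_wp}]
First let $S$ be closed of genus at least two, and apply Theorem~\ref{maintheorem}. A $C_0$-good path from $1$ to $1$ has at most $C_0$ steps. So the input is nontrivial if the output is longer than this. Otherwise, we look up the output in a finite table.

The bound $O(n\log n)$ passes to finitely generated subgroups and to finite-index supergroups, since in both cases words can be rewritten in linear time. This covers the torus, whose mapping class group is virtually free. It also covers compact surfaces with nonempty boundary. Indeed, after gluing a surface of genus two to each boundary component, the mapping class group embeds in that of a closed surface \cite[Theorem 3.18]{FM12}.

Now let $F$ have punctures. By the same gluing, we may assume that $F$ has no boundary, and we may pass to the pure group $\pmcg(F)$. Let $F'$ be obtained by replacing each puncture with a boundary component. Then $\mcg(F')\to\pmcg(F)$ is surjective with central kernel, and the center of $\pmcg(F)$ is finite \cite[\S3.4 and \S3.6]{FM12}. By residual finiteness \cite{Gro74}, this center injects into a finite quotient $Q$ of $\pmcg(F)$. Thus a word is trivial in $\pmcg(F)$ if and only if it is trivial in $Q$ and its lift commutes with every generator of $\mcg(F')$. Both conditions can be checked in time $O(n\log n)$.

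Braid groups are the mapping class groups of punctured disks.
\end{proof}

\begin{rem}
Hopcroft--Paul--Valiant \cite{HPV75} show that a multitape Turing machine with time bound $T\ge n\log n$ can be simulated in time $O(T/\log T)$ on a unit-cost random access machine. In that model, our algorithms therefore run in linear time.
\end{rem}

\subsection{The Nielsen--Thurston type}

\begin{lem}\label{shortcurve}
There are an integer $N\ge1$ and a finite set $\mathcal B$ of curves with the following property. Let $x\in G$ and $h=x^N$, and let $z$ be within $C_0$ of $\mu(1,h,h^{-1})$. If $x$ is periodic, then $h=1$. If $x$ is reducible of infinite order, then $z^{-1}hz$ fixes a curve in $\mathcal B$.
\end{lem}

\begin{proof}
A uniform power of $x$ acts trivially on $H_1(S;\Z/3)$ and so is pure \cite{Iva92}. If $x$ is periodic, this power is trivial. If $x$ is reducible of infinite order, this power is pseudo-Anosov on a proper subsurface or is a nontrivial multitwist. It then preserves a domain $Y\neq S$, fixes each curve of $\partial Y$, and has stable translation length on $\C Y$ bounded below by a uniform positive constant \cite[Proposition 3.6]{MM99}. By choosing $N$, we can thus make $d_Y(h^{-1},h)$ exceed any given uniform constant.

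Since $d_Y(1,h)=d_Y(1,h^{-1})$, the projection $\pi_Y(z)$ is uniformly close to the midpoint of a geodesic from $\pi_Y(h^{-1})$ to $\pi_Y(h)$. So $d_Y(z,h)$ and $d_Y(z,h^{-1})$ are both large. Also, $(h^{-1}|h)^Z_z$ is uniformly bounded for every $Z$.

Let $\alpha$ be a curve of $\partial Y$, and let $Z$ be a domain to which $\alpha$ projects. We claim that $d_Z(z,\alpha)$ is uniformly bounded. If $Y$ is properly nested in $Z$, then by BGI the geodesics from $\pi_Z(z)$ to $\pi_Z(h)$ and to $\pi_Z(h^{-1})$ both pass near $\pi_Z(\alpha)$, and the claim follows. Otherwise, $Y$ and $Z$ overlap. If $d_Z(z,\partial Y)>E$, then $\pi_Y(\partial Z)$ is close to $\pi_Y(z)$ by the Behrstock inequality, and hence far from $\pi_Y(h^{\pm1})$. By the same inequality, $\pi_Z(h)$ and $\pi_Z(h^{-1})$ are both close to $\pi_Z(\alpha)$. So $\pi_Z(z)$ is close to it as well, which proves the claim.

Complete $\alpha$ to a marking using the projections of $z$ to the complement of $\alpha$ and to the annulus around $\alpha$. By the claim, all projections of this marking are uniformly close to those of $z$. Hence $z^{-1}\alpha$ lies in a finite set $\mathcal B$ that does not depend on $x$. This curve is fixed by $z^{-1}hz$.
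\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_nt}]
Let the input represent $x$, and put $h=x^N$. By Theorem~\ref{thm_wp}, we can test whether $h=1$, that is, whether $x$ is periodic. Suppose that it is not. By Theorem~\ref{maintheorem} and Proposition~\ref{refine}, we compute flip paths from $1$ to $h$ and from $1$ to $h^{-1}$. Proposition~\ref{cancel}(2) then gives a word of length $O(n)$ for an element $z$ as in Lemma~\ref{shortcurve}.

A mapping class fixes a curve if and only if it commutes with the Dehn twist about that curve. Hence $x$ is reducible if and only if $z^{-1}hz$ commutes with the twist about some curve of $\mathcal B$. This amounts to $|\mathcal B|$ instances of the word problem, each of length $O(n)$.
\end{proof}

\end{document}
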